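\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\title{Nonexistence of finite-time blow-up at the centre of symmetry\\ for the harmonic map heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study harmonic map heat flows from a disc to a closed manifold that are equivariant under one rotation of finite order. We prove that the centre is never a finite-time singular point, provided that the symmetry excludes the first angular mode and that Killing fields span the directions it leaves fixed. For example, an even flow into a round sphere cannot blow up at the origin in finite time. It follows that $D$-equivariant flows from $B^2$ to $S^2$ with $D\ge2$ are global without the corotational ansatz, for every rotationally symmetric metric on the target. Neither hypothesis can be dropped. We also show that in infinite time the outermost scale of concentration cannot decay faster than exponentially, which is sharp.
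\end{abstract}

\noindent\textbf{Keywords:} harmonic map heat flow, blow-up, equivariant, neck region, conservation law

\tableofcontents

\section{Introduction}
This paper concerns singularities of the harmonic map heat flow from the unit disc $B^2\subset\mathbb C$ to a closed Riemannian manifold $N\subset\R^n$,
\begin{equation}\label{flow}
\Phi_t=\Delta\Phi+A(\Phi)(\nabla\Phi,\nabla\Phi),\qquad (x,t)\in B^2\times[0,T),
\end{equation}
where $A$ is the second fundamental form. Solutions are smooth for $t<T$ and have bounded energy,
\begin{equation}\label{energy}
\sup_{t<T}\int_{B^2}|\nabla\Phi(t)|^2\,dx\le E<\infty .
\end{equation}
We call $(x,T)$ \emph{singular} if $\nabla\Phi$ is unbounded on $\mathcal U\times[t,T)$ for every neighbourhood $\mathcal U$ of $x$ and every $t<T$, and \emph{regular} otherwise. The best understood solutions are the corotational maps into the round sphere,
\begin{equation}\label{corot}
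\Phi(re^{i\theta},t)=\big(e^{iD\theta}\sin v(r,t),\ \cos v(r,t)\big),
\end{equation}
for which \eqref{flow} becomes a scalar equation for $v$.

Struwe \cite{St} showed that singularities are caused by the concentration of energy at finitely many points. Chang, Ding and Ye \cite{CDY} found finite-time blow-up in the class \eqref{corot} with $D=1$, and the formal analysis of van den Berg, Hulshof and King \cite{BHK} indicated that there is none for $D\ge2$. Near one bubble, this was confirmed by Gustafson, Nakanishi and Tsai \cite{GNT}. For large data on $\R^2$, it was proved by K.~Kim and Merle \cite{KM} for $D\ge3$ and by Jeong and T.~Kim \cite{JK} for $D=2$. Both papers start from the bubble decomposition of Jendrej and Lawrie \cite{JL} and also classify the long-time dynamics. Samuelian \cite{Sa} proved global existence for all $D\ge2$ on $B^2$ with smooth time-dependent boundary data. These large-data results all use the ansatz \eqref{corot} and modulation around the explicit bubble $2\arctan(r^D)$.

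Our purpose is to show that neither the ansatz, nor a continuous symmetry, nor any knowledge of the bubbles is needed. Fix an integer $k\ge2$, put $\zeta=e^{2\pi i/k}$, and let $\sigma$ be an isometry of $N$ with $\sigma^k=\mathrm{id}$. We call $\Phi$ \emph{$\sigma$-equivariant} if
\[
\Phi(\zeta x,t)=\sigma\Phi(x,t).
\]
We ask that, at every fixed point $p$ of $\sigma$,
\begin{enumerate}
\item[(H1)] $\zeta$ is not an eigenvalue of $d\sigma_p$;
\item[(H2)] every vector of $T_pN$ fixed by $d\sigma_p$ is the value at $p$ of a Killing field of $N$.
\end{enumerate}
Condition (H1) holds when $\sigma=\mathrm{id}$. Condition (H2) holds when $N$ is homogeneous, and also when the fixed points of $\sigma$ are isolated.

\begin{theorem}[No finite-time blow-up at the centre]\label{main}
Assume \textup{(H1)} and \textup{(H2)}. If $\Phi$ is a $\sigma$-equivariant solution of \eqref{flow}, \eqref{energy} and $T<\infty$, then $(0,T)$ is regular.
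\end{theorem}

There is no boundary condition and no restriction on the bubbles. For instance, a symmetric cluster of bubbles cannot collapse onto the centre. For the round sphere we get a complete answer in each rotational symmetry class. Write $\mathcal R_\theta$ for the rotation of $S^2$ by the angle $\theta$ about the vertical axis.

\begin{corollary}[Homogeneous targets]\label{cor:hom}
Let $\Phi$ solve \eqref{flow}, \eqref{energy} with $T<\infty$.
\begin{enumerate}
\item[(i)] If $N$ is homogeneous and $\Phi$ is invariant under a nontrivial rotation of the disc, then $(0,T)$ is regular.
\item[(ii)] Let $N=S^2$ and $D\in\mathbb Z$. The class $\Phi(\zeta x,t)=\mathcal R_{2\pi D/k}\Phi(x,t)$ contains a solution for which $(0,T)$ is singular if and only if $D\equiv\pm1\pmod k$.
\end{enumerate}
\end{corollary}

With a continuous symmetry, the centre is the only possible singular point.

\begin{corollary}[Global existence]\label{cor:global}
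Let $(\varrho_\theta)$ be an isometric circle action on $N$. Suppose that at each fixed point no weight of the action equals $\pm1$, and that every vector of weight $0$ is the value of a Killing field. Let $\Phi$ be a smooth solution of \eqref{flow} on $\overline{B^2}\times[0,T)$, $T<\infty$, such that $\Phi(e^{i\theta}x,t)=\varrho_\theta\Phi(x,t)$ and $\Phi_t$ is bounded on $\partial B^2\times[0,T)$. Then $\nabla\Phi$ is bounded. In particular, equivariant solutions with smooth time-dependent boundary data are global.
\end{corollary}

This applies to $\varrho_\theta=\mathcal R_{D\theta}$, $D\ge2$, for every rotationally symmetric metric on $S^2$. The main theorem of \cite{Sa} is the case of the round metric and of maps of the form \eqref{corot}. The same proof also limits the speed of concentration in infinite time.

\begin{theorem}[Concentration is at most exponential]\label{rate}
Assume \textup{(H1)} and \textup{(H2)}. Let $\Phi$ be a $\sigma$-equivariant solution of \eqref{flow}, \eqref{energy} with $T=\infty$ and $\Phi_t\in L^2(B^2\times[0,\infty))$. Suppose that $\Phi(t)$ converges in $H^1_{loc}(B^2\setminus\{0\})$ as $t\to\infty$ and that $(0,\infty)$ is singular. Then there are $\eps,C>0$, times $t_j\to\infty$ and radii $r_j\to0$ with
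\[
r_j\ge e^{-Ct_j},\qquad \int_{r_j<|x|<2r_j}|\nabla\Phi(t_j)|^2\,dx=\eps^2 .
\]
\end{theorem}

\begin{remark}
The exponential rate is optimal. By \cite[Theorem 1.1 and the remarks after it]{JK}, there are corotational solutions with $D=2$ and two bubbles, whose scales satisfy $\lambda_1(t)\to\lambda_\infty>0$ and $\lambda_2(t)=\exp(-(16\pi^{-1}\lambda_\infty^{-2}+o(1))t)$.
\end{remark}

The example of \cite{CDY} shows that (H1) is needed. One might hope to remove (H2), so that Corollary \ref{cor:hom}(i) would hold for all targets. This fails even for analytic metrics arbitrarily close to a homogeneous one.

\begin{theorem}[Condition (H2) is needed]\label{counter}
Let $D\ge2$ and $0<\kappa<1$, and give $N=(\R/2\pi\mathbb Z)\times S^2$ the metric $d\xi^2+(1-\kappa\cos\xi)\,g_{S^2}$. There is a solution of \eqref{flow} with constant boundary values, equivariant under $\mathrm{id}\times\mathcal R_{D\theta}$ and hence invariant under rotation by $2\pi/D$, which blows up at the origin in finite time.
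\end{theorem}

\begin{remark}
Theorem \ref{main} says nothing about points other than the centre, and we do not recover the asymptotics of the scales obtained in \cite{KM,JK}. We also do not decide whether a bubble such as $z\mapsto z^D$, $D\ge2$, can form in finite time when there is no symmetry at all.
\end{remark}

We now describe the proof. The overall scheme is that of Waldron's theorem on the four-dimensional Yang--Mills flow \cite{Wa}, where a weighted energy identity is combined with sharp decay in the neck region. The stress-energy tensor is trace-free, so the second moment $\int|x|^2|\nabla\Phi|^2$ changes only through the weighted dissipation $\int|x|^2|\Phi_t|^2$ and a term located where the weight is cut off. Let $\mu$ be the outermost scale of concentration, as in \cite{SW}. The second moment is of size $\mu^2$, and we must show that both errors are smaller than this.

To do so we split $\Phi$ into Fourier modes on circles. Modes of order at least two decay quadratically along the neck, and (H1) removes the first mode. The zero mode does not decay by itself. We control it through (H2) and the conservation laws given by Killing fields, whose use for harmonic maps is classical \cite{He}. The observation we rely on is that the Killing components of $\Phi_t$ solve a heat equation with a source in divergence form, which is valid across the bubbles. The resulting estimates lose one factor $\log(1/\mu)$. They show that, to go from scale $2^{-j}$ to a fixed fraction of it, the flow needs either a fixed amount of time or an amount of energy of order $1/j$. Since $\sum1/j=\infty$, blow-up in finite time is impossible.

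\section{Notation}\label{sec:notation}
If $\iota$ is an isometric embedding of $N$, then so is $k^{-1/2}(\iota,\iota\circ\sigma,\dots,\iota\circ\sigma^{k-1})$. We may therefore assume that $\sigma$ is the restriction of an orthogonal map of $\R^n$. In Sections \ref{sec:notation}--\ref{sec:intervals}, (H1) and (H2) hold and $\Phi$ is a $\sigma$-equivariant solution with energy at most $E$. After rescaling, it is defined on the disc $B_8$. Implicit constants depend only on $N,\sigma,k,E$. The constant $\eps_1>0$ is small in terms of the same data, and implicit constants do not depend on it.

In these sections the radii $r,s,\mu,\rho,R$ are \emph{powers of two}, and sums over radii run over powers of two. We write $\Phi_r,\Phi_\theta$ for derivatives in polar coordinates and $e_r,e_\theta$ for the polar frame. Put
\[
\Omega_r=B_{2r}\setminus B_r,\qquad m(r,s)=\min(r/s,s/r),\qquad \chi_r(x)=\chi(|x|/r),
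\]
where $\chi$ is smooth and nonincreasing, $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. We measure $\Phi$ on annuli by
\[
a_r(t)=\|\nabla\Phi(t)\|_{L^2(\Omega_r)},\qquad
\alpha_r(t)=\sup_{\Omega_r}\big(r|\nabla\Phi(t)|+r^2|\Phi_t(t)|\big),
\]
so that $a_r\lesssim\alpha_r$. On each circle centred at $0$, $\bar f$ is the mean of $f$, and $Pf$ is $f$ with its Fourier modes $0,\pm1$ removed. The projection $P$ commutes with $\partial_r$, $\partial_\theta$, $\partial_t$ and $\Delta$.

The tensor $\mathcal S_{ij}=\partial_i\Phi\cdot\partial_j\Phi-\frac12\delta_{ij}|\nabla\Phi|^2$ is trace-free and satisfies $\partial_i\mathcal S_{ij}=\Phi_t\cdot\partial_j\Phi$. Hence, for a compactly supported $\psi(x)$,
\begin{equation}\label{stress}
\frac12\frac d{dt}\int\psi|\nabla\Phi|^2+\int\psi|\Phi_t|^2=-\int\partial_j\psi\ \Phi_t\cdot\partial_j\Phi=\int\mathcal S_{ij}\,\partial_i\partial_j\psi .
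\end{equation}
If $0\le\varphi\le1$ is a cut-off with $|\nabla\varphi|\lesssim1/r$, and $\delta^2$ is the integral of $|\Phi_t|^2$ over $\operatorname{supp}\varphi\times[t,t']$, the first equality gives
\begin{equation}\label{local}
\Big|\int\varphi^2|\nabla\Phi(t')|^2-\int\varphi^2|\nabla\Phi(t)|^2\Big|\lesssim\delta^2+\delta\,\frac{\sqrt{t'-t}}r .
\end{equation}

We use two standard facts (\cite{St}; see also \cite{LW}). First, if $T<\infty$, then a compact subset of the disc contains finitely many singular points at time $T$, and away from them $\Phi(t)$ converges smoothly to a map $\Phi(T)$ of finite energy. Second, there is $\eps_*>0$ such that, if the energy in $B_r(x)$ is at most $\eps_*^2$ at all times in $[t-r^2,t]$, then
\begin{equation}\label{epsreg}
\sup_{B_{r/2}(x)}\big(r|\nabla\Phi(t)|+r^2|\Phi_t(t)|\big)\lesssim r^{-1}\|\nabla\Phi\|_{L^2(B_r(x)\times[t-r^2,t])}.
\end{equation}
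(Once $r|\nabla\Phi|$ is bounded, $\nabla\Phi$ solves a linear parabolic system with bounded coefficients, which gives this form of the estimate.) In particular, if $\alpha_{r/2},\alpha_r,\alpha_{2r}\le\eps_1$ on $[t-r^2,t]$, then
\begin{equation}\label{mean}
\alpha_r(t)\lesssim r^{-1}\sum_{r/2\le s\le2r}\|a_s\|_{L^2(t-r^2,t)} .
\end{equation}

\section{Coercivity on circles}
Let $X$ be a basis of the Killing fields of $N$. For $V\in T_pN$, let $\langle X(p),V\rangle$ be the vector of inner products of $V$ with the elements of $X$. The next lemma is the only place where the symmetry and (H1), (H2) are used.

\begin{lemma}\label{coercive}
Let $\gamma:\R/2\pi\mathbb Z\to N$ be a loop with $|\gamma'|\le2\eps_1$ and let $V$ be a vector field along $\gamma$. Suppose that $\gamma(\theta+2\pi/k)=\sigma\gamma(\theta)$ and $V(\theta+2\pi/k)=\sigma V(\theta)$. Then
\[
\|V\|_{L^2}\lesssim\|PV\|_{L^2}+\min\Big\{\Big|\int_0^{2\pi}V\,d\theta\Big|,\ \Big|\int_0^{2\pi}\langle X(\gamma),V\rangle\,d\theta\Big|\Big\}.
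\]
\end{lemma}

\begin{proof}
Otherwise there are pairs $(\gamma_i,V_i)$ with $\sup|\gamma_i'|\to0$ and $\|V_i\|_{L^2}=1$ for which the right side tends to zero. Along a subsequence, $\gamma_i$ converges uniformly to a fixed point $p$ of $\sigma$, and $V_i$ converges in $L^2$ to a nonzero function $V^0+\operatorname{Re}(V^1e^{i\theta})$ with values in $T_pN$. Thus $V^0\in T_pN$ and $V^1\in T_pN\otimes\mathbb C$. Equivariance gives $\sigma V^0=V^0$ and $\sigma V^1=\zeta V^1$, so $V^1=0$ by (H1). Moreover $V^0=0$ or $\langle X(p),V^0\rangle=0$. In the second case $V^0=0$ by (H2). This is a contradiction.
\end{proof}

The lemma applies to $V=\Phi_\theta,\Phi_r,\Phi_t$ on the circles in $\Omega_r$ whenever $\alpha_r\le\eps_1$.

\begin{lemma}[Conservation law]\label{conserv}
The function $W=\langle X(\Phi),\Phi_t\rangle$ satisfies
\[
W=\dv\langle X(\Phi),\nabla\Phi\rangle,\qquad W_t-\Delta W=\dv F,\qquad |F|\lesssim|\nabla\Phi||\Phi_t| .
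\]
\end{lemma}

\begin{proof}
The covariant derivative $\nabla^NX$ of a Killing field is antisymmetric, and $\Phi_t$ is the tangential part of $\Delta\Phi$. This gives the first identity. It also gives
\[
F_i:=\partial_t\langle X(\Phi),\partial_i\Phi\rangle-\partial_iW=2\langle\nabla^N_{\Phi_t}X,\partial_i\Phi\rangle .
\]
Taking the divergence gives the second identity.
\end{proof}

We will use the quantities
\[
c_r=\sup_{r\le r'\le2r}\Big|\int_{B_{r'}}W\Big|,\qquad y_r=r\|P\Phi_t\|_{L^2(\Omega_r)},\qquad w_r=c_r+r\|\Phi_t\|_{L^2(\Omega_r)},
\]
where $r'$ runs over real numbers. They are functions of time, and
\begin{equation}\label{trivial}
y_r\le w_r\lesssim r\|\Phi_t\|_{L^2(B_{2r})}.
\end{equation}

\section{Estimates at a fixed time}
\begin{lemma}\label{elliptic}
Let $\mu\le\rho\le1$, and suppose that at some time $\alpha_s\le\eps_1$ for $\mu\le s\le\rho$. Then at that time, for $\mu\le r\le\rho$,
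\begin{equation}\label{ell}
a_r\lesssim c_r+a_\mu\Big(\frac\mu r\Big)^2+a_\rho\Big(\frac r\rho\Big)^2+\sum_{\mu\le s\le\rho}m(r,s)^2\,(y_s+\alpha_sa_s).
\end{equation}
\end{lemma}

\begin{proof}
We may assume $2\mu\le r\le\rho/2$. Apply Lemma \ref{coercive} to $\Phi_\theta$, which has mean zero, and to $\Phi_r$, for which Lemma \ref{conserv} gives
\[
r'\int_0^{2\pi}\langle X(\Phi),\Phi_r\rangle(r'e^{i\theta})\,d\theta=\int_{B_{r'}}W .
\]
We obtain $a_r\lesssim c_r+\|\nabla P\Phi\|_{L^2(\Omega_r)}$.

Put $\Psi=(\chi_\rho-\chi_\mu)P\Phi$ and $g=\Delta\Psi$. Then $\Psi=P\Phi$ on $\Omega_r$, and $Pg=g$. By \eqref{flow} and the Poincar\'e inequality on circles,
\[
g_s:=s\|g\|_{L^2(\Omega_s)}\lesssim y_s+\alpha_sa_s+a_s1_{s\in\{\mu,\rho\}}\qquad(\mu\le s\le\rho),
\]
and $g$ vanishes on the other annuli. Since $\Psi$ is real and compactly supported, it suffices to estimate $\partial_z\Psi(z)=\frac1{4\pi}\int\frac{g(z')}{z-z'}\,dz'$, where $dz'$ is the area element.

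Let $z\in\Omega_r$ and $z'\in\Omega_s$. If $s\le r/4$, we may subtract $1/z+z'/z^2$ from the kernel because $Pg=g$, and what remains is $O(s^2/r^3)$. If $s\ge4r$, we may subtract $-1/z'$, and what remains is $O(r/s^2)$. For $r/2\le s\le2r$ we use Young's inequality. In each case, $\Omega_s$ contributes $O(m(r,s)^2g_s)$ to $\|\nabla\Psi\|_{L^2(\Omega_r)}$.
\end{proof}

\begin{corollary}\label{fixed}
If $\alpha_s\le\eps_1$ for $\mu\le s\le1$ at some time, then at that time, for $\mu\le r\le1$,
\begin{align}
a_r&\lesssim\eps_1\big((\mu/r)^{3/2}+r^{3/2}\big)+\sum_{\mu\le s\le1}m(r,s)^{3/2}w_s\label{fixed1}\\
&\lesssim(\mu/r)^{3/2}+r^{3/2}+r\|\Phi_t\|_{L^2(B_2)} .\label{fixed2}
\end{align}
\end{corollary}

\begin{proof}
Apply Lemma \ref{dyadic}(i) with $\nu=2$ to \eqref{ell} with $\rho=1$, and then use \eqref{trivial}.
\end{proof}

\section{$L^2$-estimate for $\Phi_t$}
Let $2\mu\le\rho\le1/2$ and let $J$ be a compact time interval with $|J|\le5\rho^2$. Let $0\le\eta\le1$ be a smooth function on $J$ that vanishes at the left endpoint, with $|\eta'|\lesssim\rho^{-2}$. Put
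\[
\delta=\|\Phi_t\|_{L^2(B_2\times J)},\qquad b_s=\sup_J\alpha_s,\qquad z_s=s^{-1}\|\eta w_s\|_{L^2(J)} .
\]

\begin{lemma}\label{parabolic}
If $b_s\le\eps_1$ for $\mu\le s\le2\rho$, then for $\mu\le r\le\rho$,
\begin{align}
z_r&\lesssim\delta\Big(\frac\mu r+\frac r\rho\Big)+\sum_{\mu\le s\le\rho}m(r,s)\,b_sz_s,\label{par1}\\
r^{-1}\|\eta y_r\|_{L^2(J)}&\lesssim\delta\Big(\frac\mu r+\Big(\frac r\rho\Big)^{3/2}\Big)+\sum_{\mu\le s\le r}\frac sr\,b_sz_s+\sum_{r<s\le\rho}\frac{r^2}{s^2}\,b_sz_s .\label{par2}
\end{align}
\end{lemma}

\begin{proof}
For $r=\mu$ both bounds follow from \eqref{trivial}, so let $r\ge2\mu$. Only the disc $B_{4\rho}$ will be used, and we rescale so that $\rho=1$. Put $\varphi=\chi_2-\chi_\mu$ and
\[
Z^0=\eta\chi_2\overline W,\qquad Z^1=\eta\varphi P\Phi_t .
\]

\emph{Step 1: the equations.} We claim that each $Z\in\{Z^0,Z^1\}$ solves
\[
Z_t-\Delta Z=\dv H+g\quad\text{on }\R^2\times J,
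\]
where $\|g\|_{L^2(\R^2\times J)}\lesssim\delta$ and $H$ is supported in $B_4$ and has mean zero on every circle centred at $0$. Moreover, if $f_s=s\|H\|_{L^2(\Omega_s\times J)}$ for $s\ge\mu$ and $f_{\mu/2}=\|H\|_{L^2(J;L^1(B_\mu))}$, then
\begin{equation}\label{source}
f_s\lesssim\delta\quad\text{for }s\in\{\mu/2,\mu,2\},\qquad f_s\lesssim b_sz_s\quad\text{for }2\mu\le s\le1 .
\end{equation}

Let $F^r,F^\theta$ denote the polar components of a vector field $F$. Averaging Lemma \ref{conserv} over circles gives $\overline W_t-\Delta\overline W=\dv(\overline{F^r}e_r)$. So for $Z^0$ we take
\[
H=\eta\chi_2\overline{F^r}e_r-2\eta\overline W\nabla\chi_2,\qquad
g=\eta'\chi_2\overline W+\eta\overline W\Delta\chi_2-\eta\overline{F^r}\partial_r\chi_2 .
\]
On $B_\mu$ we use $\|F(t)\|_{L^1(B_\mu)}\lesssim E^{1/2}\|\Phi_t(t)\|_{L^2(B_\mu)}$, and on $\Omega_s$ we use $|F|\lesssim b_ss^{-1}|\Phi_t|$.

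For $Z^1$, differentiate \eqref{flow} in time. Extend $A(\Phi)$ to a symmetric bilinear map on $\R^n$ and move a derivative off the term $2A(\Phi)(\partial_i\Phi,\partial_i\Phi_t)$. This gives
\[
(\partial_t-\Delta)\Phi_t=\dv\widetilde F+G,\qquad \widetilde F_i=2A(\Phi)(\partial_i\Phi,\Phi_t),\qquad |G|\lesssim(|\nabla\Phi|^2+|\Phi_t|)|\Phi_t| .
\]
Thus $s|\widetilde F|+s^2|G|\lesssim b_s|\Phi_t|$ on $\Omega_s$. A function $h$ with $Ph=h$ equals $\dv(|x|(\partial_\theta^{-1}h)e_\theta)$, where $\partial_\theta^{-1}h$ is the primitive of mean zero. So we can take $g=\eta'\varphi P\Phi_t$ and
\[
H=\eta\Big[\varphi(P\widetilde F^r\,e_r+P\widetilde F^\theta\,e_\theta)-2P\Phi_t\,\nabla\varphi+|x|\,\partial_\theta^{-1}\big(\varphi PG+P\Phi_t\,\Delta\varphi-P\widetilde F^r\,\partial_r\varphi\big)e_\theta\Big].
\]
In both cases \eqref{source} follows. The polar components of $H$ have no modes $\pm1$, so $H$ has mean zero on circles. This proves the claim.

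\emph{Step 2: the heat kernel.} Let $\Gamma_t$ be the heat kernel. Duhamel's formula gives $Z=Z_g+\sum_{\mu/2\le s\le2}Z_s$. Here $Z_g$ is the space-time convolution of $g$ with $\Gamma$, and $Z_s$ is that of $H1_{\Omega_s}$ with $\nabla\Gamma$. For $s=\mu/2$ we replace $\Omega_s$ by $B_\mu$. Each piece of $H$ has $L^2_tL^1_x$-norm $O(f_s)$. We use Young's inequality in time together with
\[
|\nabla^l\Gamma_t(x)|\lesssim(|x|^2+t)^{-1-l/2},\qquad \int_0^\infty\sup_{|x|\ge d}|\nabla^l\Gamma_t(x)|\,dt\lesssim d^{-l}\qquad(l=1,2).
\]
Write $\|\cdot\|_r$ for the norm of $L^2(\Omega_r\times J)$.

If $s\le r/4$, the mean-zero property lets us replace $\nabla\Gamma_t(x-x')$ by $\nabla\Gamma_t(x-x')-\nabla\Gamma_t(x)$, which is $O(s(r^2+t)^{-2})$. Hence $\|Z_s\|_r\lesssim(s/r)f_s$.

If $r/2\le s\le2r$, then $\|Z_s\|_r\lesssim f_s$, because $\nabla\Gamma$ has norm $O(r)$ in $L^1(B_{6r}\times(0,\infty))$.

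If $s\ge4r$, then $Z_s$ and $\nabla Z_s$ have norms $O(f_s/s)$ and $O(f_s/s^2)$ in $L^2(J;L^\infty(B_{2r}))$. Since $P$ annihilates constants, $\|Z_s\|_r\lesssim(r/s)f_s$ and $\|PZ_s\|_r\lesssim(r/s)^2f_s$.

The operator $e^{t\Delta}$ maps $L^2$ to $C^{1/2}$ with norm $O(t^{-3/4})$ for $t\le5$. So $Z_g$ has norm $O(\delta)$ in $L^2(J;C^{1/2}(\R^2))$, which gives $\|Z_g\|_r\lesssim r\delta$ and $\|PZ_g\|_r\lesssim r^{3/2}\delta$.

Finally we estimate $\int\chi_rZ\,dx$ in $L^2(J)$. By the sup bounds just obtained, $Z_g$ contributes $O(r^2\delta)$, and $Z_s$ with $s\ge4r$ contributes $O(r^2f_s/s)$. For $s\le2r$, we move the heat kernel onto $\chi_r$. The function $e^{t\Delta}\chi_r$ is radial, so
\[
|\nabla e^{t\Delta}\chi_r(x')|\le|x'|\,\|\nabla^2e^{t\Delta}\chi_r\|_{L^\infty}\lesssim|x'|\,r^2(r^2+t)^{-2}.
\]
The time integral of the right side is $O(|x'|)$, so $Z_s$ contributes $O(sf_s)$. Altogether,
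\begin{equation}\label{Zbound}
\|Z\|_r+r^{-1}\Big\|\int\chi_rZ\,dx\Big\|_{L^2(J)}\lesssim r\delta+\sum_sm(r,s)f_s .
\end{equation}

\emph{Step 3: conclusion.} Lemma \ref{coercive} with $V=\Phi_t$ gives $\|\eta\Phi_t\|_r\lesssim\|Z^0\|_r+\|Z^1\|_r$. Also $\eta c_r\lesssim|\int\chi_rZ^0|+r\|\eta\Phi_t\|_{L^2(\Omega_r)}$. So \eqref{par1} follows from \eqref{source} and \eqref{Zbound}. Since $\eta P\Phi_t=PZ^1$ on $\Omega_r$, the bounds on $Z_s$ for $s\le2r$, on $PZ_s$ for $s\ge4r$ and on $PZ_g$ give \eqref{par2}.
\end{proof}

\section{Neck estimates}
We now combine the last two sections. A first pass gives decay with a non-optimal exponent. This makes the coefficients $b_s$ summable, and a second pass then gives the sharp exponents.

\begin{proposition}\label{neck}
Let $4\mu\le\rho\le1/4$, $J_0=[t_*-5\rho^2,t_*]$ and $I=[t_*-\rho^2,t_*]$. Suppose that $\alpha_r\le\eps_1$ on $J_0$ for $\mu\le r\le1$ and that $\delta:=\|\Phi_t\|_{L^2(B_2\times J_0)}\le\eps_1$. Put
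\[
\beta=\Big(\frac\mu\rho\Big)^{3/2}+\rho^{3/2},\qquad S_r=\frac{\mu^2}{r^2}+\beta\,\frac{r^2}{\rho^2},\qquad U_r=\delta\Big(\mu+\frac{r^2}\rho\Big).
\]
Then, for $\mu\le r\le\rho/2$,
\begin{equation}\label{neckest}
\|\Phi_t\|_{L^2(\Omega_r\times I)}\lesssim\frac{U_r}r,\qquad \|a_r\|_{L^2(I)}\lesssim\rho S_r+U_r,\qquad \sup_Ia_r\lesssim S_r+\frac{U_r}r .
\end{equation}
\end{proposition}

\begin{proof}
Let $J_i=[t_*-(5-i)\rho^2,t_*]$, so that $I=J_4$.

\emph{First pass.} Use Lemma \ref{parabolic} on $J_0$ with $\eta=1$ on $J_1$. Lemma \ref{dyadic}(i) with $\nu=1$ for $s\le\rho$, and \eqref{trivial} for $s\ge\rho$, give
\[
s^{-1}\|w_s\|_{L^2(J_1)}\lesssim\delta\big((\mu/s)^{3/4}+\min(1,s/\rho)^{3/4}\big),\qquad\mu\le s\le1 .
\]
Insert this in \eqref{fixed1} and use \eqref{mean}. Since $m(r,s)^{3/2}s/r\le m(r,s)^{1/2}$ and $\delta\le\eps_1$, we get
\begin{equation}\label{dini}
b_r:=\sup_{J_2}\alpha_r\lesssim\eps_1\big((\mu/r)^{1/2}+(r/\rho)^{1/2}\big),\qquad\mu\le r\le\rho .
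\end{equation}
(For $r=\mu$ this is the hypothesis.) In particular $\sum_{\mu\le r\le\rho}b_r\lesssim\eps_1$.

\emph{Second pass for $\Phi_t$.} Use Lemma \ref{parabolic} on $J_2$ with $\eta=1$ on $J_3$. We have $m(r,s)U_s/s\le U_r/r$, so Lemma \ref{dyadic}(ii) gives
\begin{equation}\label{wsharp}
z_r\lesssim U_r/r,\qquad\text{hence}\qquad\|w_r\|_{L^2(J_3)}\lesssim U_r\qquad(\mu\le r\le\rho).
\end{equation}
This contains the first bound in \eqref{neckest}. By \eqref{dini} and \eqref{wsharp},
\[
b_sz_s\lesssim\delta\big(b_s\,\mu/s+(\mu s)^{1/2}/\rho+(s/\rho)^{3/2}\big).
\]
Sum this in \eqref{par2} and use $(\mu r)^{1/2}/\rho\le\mu/r+(r/\rho)^2$. The result is $\|y_r\|_{L^2(J_3)}\lesssim\delta(\mu+r^{5/2}\rho^{-3/2})$. Therefore
\begin{equation}\label{ysharp}
\sum_{\mu\le s\le\rho}m(r,s)^2\|y_s\|_{L^2(J_3)}\lesssim U_r .
\end{equation}

\emph{Second pass for $\nabla\Phi$.} By \eqref{fixed2}, $a_\rho\lesssim\beta+\rho\|\Phi_t\|_{L^2(B_2)}$. So on $J_3$, Lemma \ref{elliptic} gives
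\[
a_r\lesssim S_r+g_r+\sum_{\mu\le s\le\rho}m(r,s)^2b_sa_s,\qquad g_r:=c_r+\frac{r^2}\rho\|\Phi_t\|_{L^2(B_2)}+\sum_{\mu\le s\le\rho}m(r,s)^2y_s .
\]
By \eqref{wsharp} and \eqref{ysharp}, $\|g_r\|_{L^2(J_3)}\lesssim U_r$. Apply Lemma \ref{dyadic}(ii) at each time. As $m(r,s)^2S_s\le S_r$ and $m(r,s)^2U_s\le U_r$, we find
\[
a_r(t)\lesssim S_r+h_r(t)\quad\text{on }J_3,\qquad\|h_r\|_{L^2(J_3)}\lesssim U_r\qquad(\mu\le r\le\rho),
\]
for some functions $h_r\ge0$. The second bound in \eqref{neckest} follows. The third follows from \eqref{mean} if $r\ge2\mu$, and is trivial if $r=\mu$.
\end{proof}

\section{Concentration intervals}\label{sec:intervals}
Suppose that $(0,T)$ is singular, where either $T<\infty$, or $T=\infty$ and the hypotheses of Theorem \ref{rate} hold. Fix $\eps>0$ small in terms of $\eps_1$. If $T<\infty$, then \eqref{stress} shows that $\Phi_t$ is square integrable on $B_{1/2}\times[0,T)$. After a parabolic rescaling and a translation in time, we may therefore assume that $\Phi$ is defined on $B_8\times[0,T)$ with $T\in\{2,\infty\}$, that $\Phi(t)\to\Phi(T)$ in $H^1_{loc}(B_8\setminus\{0\})$, and that
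\begin{equation}\label{normal}
\int_{B_8}|\nabla\Phi(T)|^2<\eps^2,\qquad\|\Phi_t\|_{L^2(B_8\times[0,T))}\le\eps^3 .
\end{equation}
In this section $\|\Phi_t\|$ denotes the norm in $L^2(B_8)$.

\begin{lemma}\label{pointwise}
Let $1\le t<T$ and $\mu\le1$. If $a_s(t)\le\eps$ for $\mu/2\le s\le2$, then $\alpha_r\le\eps_1$ on $[t-\mu^2/2,t]$ for $\mu\le r\le1$.
\end{lemma}

\begin{proof}
Let $x\in\Omega_r$. By \eqref{local} and \eqref{normal}, the energy in $B_{r/4}(x)$ is at most $4\eps^2$ at all times in $[t-r^2,t]$. Hence \eqref{epsreg} gives $\alpha_r\lesssim\eps$ on $[t-r^2/2,t]$.
\end{proof}

\begin{lemma}\label{nontrivial}
There are times $t$ arbitrarily close to $T$ at which $a_r(t)\ge\eps$ for some $r\le2$.
\end{lemma}

\begin{proof}
If not, then Lemma \ref{pointwise} and \eqref{fixed2} apply near $T$ with $\mu$ arbitrarily small. They give $\int_{B_{2\rho}}|\nabla\Phi|^2\lesssim\rho^3+\rho^2\|\Phi_t\|^2$. Fix a small $\rho$ and let $t$ be close to $T$. At some time in $[t-\rho^2,t]$ the right side is $O(\rho^3+\eps^6)$. By \eqref{local}, the energy in $B_\rho$ is $O(\rho^3+\eps^3)$ on the whole interval. Then \eqref{epsreg} shows that $(0,T)$ is regular, a contradiction.
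\end{proof}

For large $j$ we can thus define
\[
T_j=\sup\Big\{t\in[1,T):\ \max_{2^{-j}\le r\le2}a_r(t)\ge\eps\Big\}.
\]
The sequence $T_j$ is nondecreasing. We have $T_j<T$ by \eqref{normal}, and $T_j\to T$ by Lemma \ref{nontrivial}. By continuity, the maximum equals $\eps$ at time $T_j$ and is at most $\eps$ afterwards. A radius at which it is attained at time $T_j$ tends to zero as $j\to\infty$, again by \eqref{normal}.

\begin{proposition}[The cost of concentration]\label{cost}
There are an integer $q\ge1$ and $c_*>0$ such that, for all large $j$,
\[
T_{j+q}-T_j\ge c_*\qquad\text{or}\qquad\int_{T_j}^{T_{j+q}}\|\Phi_t\|^2\,dt\ge\frac{c_*}j .
\]
\end{proposition}

\begin{proof}
We will choose a large power of two $K$, then $q$, then $c_*$. We write $o(1)$ for a quantity that tends to zero as $c_*\to0$ and $j\to\infty$, with $K$ and $q$ fixed.

Suppose that both inequalities fail for some large $j$. Choose $i\le j$ with $a_{2^{-i}}(T_j)=\eps$. Then $i$ is large, $T_i=T_j$ and $T_{i+q}\le T_{j+q}$, so both inequalities also fail for $i$. We may therefore assume $i=j$. Put
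\[
\mu=2^{1-j},\quad t_0=T_j,\quad t_1=T_{j+q},\quad\delta^2=\int_{t_0}^{t_1}\|\Phi_t\|^2\,dt,\quad L=Kj .
\]
Then $a_{\mu/2}(t_0)=\eps$, $t_1-t_0=o(1)$ and $L\delta^2=o(1)$. By Lemma \ref{pointwise}, $\alpha_r\le\eps_1$ on $[t_0,t_1]$ for $\mu\le r\le1$. Since $T_j\to T$, we also have
\begin{equation}\label{tail}
\int_{t_0-\mu^2}^T\|\Phi_t\|^2\,dt=o(1).
\end{equation}
We claim that, if $K$ is large enough,
\begin{equation}\label{claim}
\int_{B_{K\mu}}|x|^2|\nabla\Phi(t)|^2\,dx\ge\frac{\eps^2\mu^2}{64}\qquad\text{for all }t\in[t_0-\mu^2,t_1].
\end{equation}

\emph{Step 1: short times.} Let $t_0-\mu^2\le t\le\min(t_1,t_0+400L\mu^2)$. Apply \eqref{local} with a cut-off equal to $1$ on $\Omega_{\mu/2}$ and supported in $B_{2\mu}\setminus B_{\mu/4}$. The error is $o(1)$, by $L\delta^2=o(1)$ and \eqref{tail}. Hence
\begin{equation}\label{short}
\int_{B_{2\mu}}|x|^2|\nabla\Phi(t)|^2\,dx\ge\frac{\eps^2\mu^2}{32}.
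\end{equation}

\emph{Step 2: long times.} Let $M_R(t)=\int|x|^2\chi_R|\nabla\Phi(t)|^2$, which is nondecreasing in $R$. The Hessian of $|x|^2\chi_R$ is twice the identity on $B_R$ and is bounded on $\Omega_R$. As $\mathcal S$ is trace-free, \eqref{stress} gives
\begin{equation}\label{virial}
-M_R'(t)\lesssim\int_{B_{2R}}|x|^2|\Phi_t|^2\,dx+a_R(t)^2 .
\end{equation}

Fix $t\in(t_0+400L\mu^2,t_1]$. We go backwards from $t^0=t$. Let $\rho_l$ be the largest power of two with $6\rho_l^2\le t^l-t_0$, and put $t^{l+1}=t^l-\rho_l^2$. We stop at the first index $l_*$ with $t^{l_*}\le t_0+400L\mu^2$. For $l<l_*$ we have $4\mu\sqrt L\le\rho_l\le\sqrt{t_1-t_0}$ and
\[
[t^l-5\rho_l^2,t^l]\subset[t_0+\rho_l^2,\,t_0+24\rho_l^2]\cap[t_0,t_1].
\]
Each value of $\rho_l$ occurs at most $18$ times. So $l_*\lesssim j$, and these intervals have bounded overlap. Proposition \ref{neck} applies on each of them, with parameters $\beta_l$ and $\delta_l$, and $\sum_l\delta_l^2\lesssim\delta^2$.

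Let $R_l$ be the largest power of two with
\[
R_l^4\le\frac{\mu^2\rho_l^2}{\omega_l},\qquad\omega_l:=\frac1L+\rho_l^{3/2}.
\]
The function $\rho\mapsto\rho^2/(L^{-1}+\rho^{3/2})$ is increasing, so $R_{l+1}\le R_l$. Since $1/L\le\omega_l\le1$ and $\rho_l\ge4\mu\sqrt L$, we have $2\mu\le R_l\le\rho_l/2$. Dropping the index $l$, we also have
\begin{equation}\label{choice}
\frac{\rho^2\mu^4}{R^4}\lesssim\mu^2\Big(\frac1L+\rho^{3/2}\Big),\qquad\frac{R^4}{\rho^2}\le\mu^2L,\qquad\beta^2\frac{R^4}{\rho^2}\lesssim\mu^2\Big(L\frac{\mu^3}{\rho^3}+\rho^{3/2}\Big).
\end{equation}
Integrate \eqref{virial} over $[t^{l+1},t^l]$ with $R=R_l$. On $B_\mu$ use $|x|\le\mu$, and on the annuli use \eqref{neckest}. There are $O(j)$ annuli, so \eqref{choice} gives
\begin{align*}
M_{R_l}(t^{l+1})-M_{R_l}(t^l)&\lesssim\mu^2\delta_l^2+\sum_{\mu\le r\le R_l}U_r^2+\rho_l^2S_{R_l}^2\\
&\lesssim\mu^2\Big(L\delta_l^2+\frac1L+\rho_l^{3/2}+L\frac{\mu^3}{\rho_l^3}\Big).
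\end{align*}
The sum of the last expression over $l<l_*$ is at most a constant times
\[
\mu^2\big(L\delta^2+j/L+(t_1-t_0)^{3/4}+L^{-1/2}\big)=\mu^2\big(1/K+o(1)\big).
\]
Since $R_{l+1}\le R_l$, the inequalities can be chained. With \eqref{short} at time $t^{l_*}$, we obtain
\[
M_{R_0}(t)\ge\mu^2\big(\eps^2/32-C/K-o(1)\big).
\]
The part of $M_{R_0}(t)$ that lies outside $B_{K\mu}$ is controlled by the third bound in \eqref{neckest} on the interval with $l=0$. By \eqref{choice},
\[
\sum_{K\mu\le r\le R_0}r^2a_r(t)^2\lesssim\frac{\mu^2}{K^2}+\beta_0^2\frac{R_0^6}{\rho_0^4}+\delta^2\Big(j\mu^2+\frac{R_0^4}{\rho_0^2}\Big)\lesssim\mu^2\big(K^{-2}+o(1)\big).
\]
Fixing $K$ large in terms of $\eps$ proves \eqref{claim}.

\emph{Step 3: contradiction.} Let $\mu'=2^{-q}\mu$. By the definition of $t_1$ and Lemma \ref{pointwise}, $\alpha_r\le\eps_1$ on $[t_1-\mu'^2/2,t_1]$ for $\mu'\le r\le1$. By \eqref{tail}, this interval contains a time $t$ with $\mu^2\|\Phi_t(t)\|^2=o(1)$. At that time, \eqref{fixed2} with $\mu'$ in place of $\mu$ gives
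\[
\int_{B_{K\mu}}|x|^2|\nabla\Phi(t)|^2\lesssim\mu'^2+\sum_{\mu'\le r\le K\mu}r^2\Big(\frac{\mu'^3}{r^3}+r^3+r^2\|\Phi_t(t)\|^2\Big)\lesssim\mu^2\big(4^{-q}+o(1)\big).
\]
For $q$ large, $c_*$ small and $j$ large, this contradicts \eqref{claim}.
\end{proof}

\section{Completion of the proofs}
\begin{proof}[Proof of Theorems \ref{main} and \ref{rate}]
Suppose that $(0,T)$ is singular, and normalize as in Section \ref{sec:intervals}. The integrals in Proposition \ref{cost} have a finite sum, since each time lies in the interior of at most $q$ of the intervals $[T_j,T_{j+q}]$. So the set of $j$ for which the second alternative holds has a finite sum of reciprocals, and hence has density zero. The first alternative therefore holds for a set of $j$ of density one. Summing it gives
\[
qT_{j+q}\ge c_*j/2\qquad\text{for large }j.
\]
This is impossible if $T<\infty$, which proves Theorem \ref{main}.

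If $T=\infty$, take $t_j=T_j$ and a radius $r_j\ge2^{-j}$ with $a_{r_j}(T_j)=\eps$. Then $r_j\to0$ and $r_j\ge e^{-Ct_j}$. Undoing the normalization only changes $C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hom}]
The rotations that preserve $\Phi$ form a closed subgroup of the circle. If it is nontrivial, it contains $e^{2\pi i/k}$ for some $k\ge2$. Now (i) is Theorem \ref{main} with $\sigma=\mathrm{id}$.

In (ii), the case $D\equiv0$ is covered by (i). If $D\not\equiv0,\pm1$, the fixed points of $\sigma=\mathcal R_{2\pi D/k}$ are the poles, where the eigenvalues are $\zeta^{\pm D}\ne\zeta$. So Theorem \ref{main} applies. If $D\equiv\pm1$, the class contains the singular solution of \cite{CDY} or its mirror image.
\end{proof}

From now on $r$ is the radial variable, and constants may depend on the solution.

\begin{lemma}\label{away}
Let $\Phi$ be a smooth solution on $\overline{B^2}\times[0,T)$, $T<\infty$, that is equivariant for an isometric circle action on $N$, with $\Phi_t$ bounded on $\partial B^2\times[0,T)$. Then \eqref{energy} holds, and $\nabla\Phi$ is bounded on $\{r_0\le|x|\le1\}\times[0,T)$ for every $r_0>0$.
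\end{lemma}

\begin{proof}
By equivariance, the boundary values of $\Phi_t$ extend to an $\R^n$-valued function on the disc that is bounded together with its gradient. Let $Y$ be its projection onto $T_\Phi N$. Then
\[
\int_{\partial B^2}\Phi_r\cdot\Phi_t=\int_{B^2}(\Phi_t\cdot Y+\nabla\Phi\cdot\nabla Y)\le\frac12\int_{B^2}|\Phi_t|^2+C\int_{B^2}(1+|\nabla\Phi|^2).
\]
The energy identity and Gronwall's inequality give \eqref{energy} and $\Phi_t\in L^2(B^2\times[0,T))$.

Let $\phi(r,t)$ be the restriction of $\Phi$ to the ray $\theta=0$. On $r_0/4\le r\le1$ we have $|\phi_t-\phi_{rr}|\lesssim1+|\phi_r|^2$, with $\phi_r\in L^\infty_tL^2_r$ and $\phi_t\in L^2_{t,r}$. The one-dimensional inequality $\|\phi_r\|_{L^4}^2\lesssim\|\phi_r\|_{L^2}^{3/2}\|\phi_r\|_{H^1}^{1/2}$ gives $\phi_{rr}\in L^2_{t,r}$, and so $\phi_r\in L^6_{t,r}$. Thus $\phi_t-\phi_{rr}\in L^3_{t,r}$, and $\phi(1,\cdot)$ is Lipschitz. Linear $L^p$ estimates give $\phi_r\in L^p_{t,r}$ on $r\ge r_0/2$ for all $p<\infty$. A second application shows that $\phi_r$ is bounded on $r\ge r_0$.
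\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:global}]
The action has finitely many isotropy groups and finitely many weights. Choose $k$ larger than the order of every finite isotropy group, and such that all weights have absolute value at most $k-2$. Then $\sigma=\varrho_{2\pi/k}$ has the same fixed points as the action, and it satisfies (H1) and (H2). Lemma \ref{away} and Theorem \ref{main} show that $\nabla\Phi$ is bounded. With smooth boundary data, a solution with bounded gradient continues past $T$ by standard parabolic theory.
\end{proof}

\section{Blow-up without the conservation law}
We prove Theorem \ref{counter}. The mechanism is known. Qing and Tian \cite{QT} showed that no neck survives in infinite time, so a flow that is forced to form a neck must blow up earlier. Topping \cite{To} used warped products to produce necks. We give a direct argument that works for every $D$.

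\begin{proof}[Proof of Theorem \ref{counter}]
Let $f=1-\kappa\cos\xi$. For maps $\Phi=(\xi(r,t),\,e^{iD\theta}\sin v(r,t),\,\cos v(r,t))$, the flow reads
\begin{align}
r\xi_t&=(r\xi_r)_r-\frac\kappa2\sin\xi\,\Big(v_r^2+\frac{D^2}{r^2}\sin^2v\Big)r,\label{xi}\\
rfv_t&=(rfv_r)_r-\frac{fD^2}r\sin v\cos v .\label{v}
\end{align}
Take initial data with $\xi\equiv\pi/2$ and with $v$ smooth, equal to $0$ near $r=0$ and to $\pi$ near $r=1$. Keep the boundary values fixed. By uniqueness the solution keeps this form, with $v(0,t)=0$. Its energy decreases, and $0\le\xi\le\pi$ by the maximum principle.

We show that $d:=\|\Phi_t(t)\|_{L^2(B^2)}$ is bounded below independently of $t$. Assume $d\le1$. Integrating $\partial_i(x_j\mathcal S_{ij})=\Phi_t\cdot(x\cdot\nabla\Phi)$ over $B_r$ gives
\begin{equation}\label{poho}
r|\xi_r|+r|v_r|\lesssim|\sin v|+\sqrt{rd}.
\end{equation}
Let $0<\vartheta<\pi/4$, let $V=\pi-v$, and let $r_\vartheta>0$ be the largest radius at which $|V|=\vartheta$. Multiply \eqref{v} by $V/\sqrt{V^2+\nu^2}$, integrate by parts on $[r_\vartheta,1]$ and let $\nu\to0$. The term containing $V_r^2$ has a favourable sign, and \eqref{poho} bounds the boundary terms. This gives
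\[
\int_{r_\vartheta}^1|\sin v|\,\frac{dr}r\lesssim\vartheta+\sqrt d .
\]
By \eqref{poho} again, $|\xi-\pi/2|\lesssim\vartheta+\sqrt d$ on $[r_\vartheta,1]$. Fix $\vartheta$ small. If $d$ is small, then $\sin\xi\ge1/2$ on $[r_\vartheta,1]$. Integrate \eqref{xi} over $[0,1]$. Since $\sin\xi\ge0$ everywhere,
\[
\xi_r(1)\ge-Cd+\frac{\kappa D}2\int_{r_\vartheta}^1|v_r\sin v|\,dr\ge-Cd+\frac{\kappa D}2(1-\cos\vartheta).
\]
On the other hand, $|\xi_r(1)|\lesssim\sqrt d$ by \eqref{poho}, because $v(1)=\pi$. Hence $d\ge d_0$ for some $d_0>0$ independent of $t$.

The integral of $d^2$ in time is bounded by the initial energy, so the maximal time of existence is finite. By Lemma \ref{away}, the singularity is at the origin.
\end{proof}

\appendix
\section{Dyadic sums}
\begin{lemma}\label{dyadic}
Let $\nu\in\{1,2\}$, and let $x_r,g_r,b_r\ge0$ be indexed by a finite set of powers of two. Suppose that $x_r\le g_r+\sum_sm(r,s)^\nu b_sx_s$ for every $r$.
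\begin{enumerate}
\item[(i)] If $\max_sb_s$ is smaller than an absolute constant, then $x_r\le2\sum_sm(r,s)^{3\nu/4}g_s$.
\item[(ii)] If $\sum_sb_s\le1/2$, then $x_r\le g_r+2\sum_sm(r,s)^\nu b_sg_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the matrix with entries $m(r,s)^\nu b_s$. In both cases its row sums are at most $1/2$, so $x\le\sum_{l\ge0}\mathcal K^lg$. We use $m(r,s)m(s,s')\le m(r,s')$. In case (i) it gives
\[
\sum_sm(r,s)^\nu m(s,s')^{3\nu/4}\le m(r,s')^{3\nu/4}\sum_sm(r,s)^{\nu/4}\le C\,m(r,s')^{3\nu/4},
\]
so the entries of $\mathcal K^l$ are at most $2^{-l}m(r,s)^{3\nu/4}$. In case (ii) it shows that they are at most $2^{1-l}m(r,s)^\nu b_s$ for $l\ge1$. Summing over $l$ proves both statements.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BHK} J.~B. van den Berg, J.~Hulshof, J.~R. King, \emph{Formal asymptotics of bubbling in the harmonic map heat flow}, SIAM J. Appl. Math. 63 (2003), 1682--1717.
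\bibitem{CDY} K.-C. Chang, W.-Y. Ding, R.~Ye, \emph{Finite-time blow-up of the heat flow of harmonic maps from surfaces}, J. Differential Geom. 36 (1992), 507--515.
\bibitem{GNT} S.~Gustafson, K.~Nakanishi, T.-P. Tsai, \emph{Asymptotic stability, concentration, and oscillation in harmonic map heat-flow, Landau--Lifshitz, and Schr\"odinger maps on $\R^2$}, Comm. Math. Phys. 300 (2010), 205--242.
\bibitem{He} F.~H\'elein, \emph{Regularity of weakly harmonic maps from a surface into a manifold with symmetries}, Manuscripta Math. 70 (1991), 203--218.
\bibitem{JL} J.~Jendrej, A.~Lawrie, \emph{Bubble decomposition for the harmonic map heat flow in the equivariant case}, Calc. Var. Partial Differential Equations 62 (2023); arXiv:2210.14963.
\bibitem{JK} U.~Jeong, T.~Kim, \emph{Classification for the $2$-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in dimension $6$}, arXiv:2609.27683.
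\bibitem{KM} K.~Kim, F.~Merle, \emph{On classification of global dynamics for energy-critical equivariant harmonic map heat flows and radial nonlinear heat equation}, Comm. Pure Appl. Math. (2025); arXiv:2404.04247.
\bibitem{LW} F.~Lin, C.~Wang, \emph{The Analysis of Harmonic Maps and Their Heat Flows}, World Scientific, 2008.
\bibitem{QT} J.~Qing, G.~Tian, \emph{Bubbling of the heat flows for harmonic maps from surfaces}, Comm. Pure Appl. Math. 50 (1997), 295--310.
\bibitem{Sa} D.~Samuelian, \emph{Nonexistence of finite-time blow-up for the equivariant harmonic map heat flow from $B^2$ to $S^2$}, arXiv:2606.24555.
\bibitem{SW} C.~Song, A.~Waldron, \emph{Harmonic map flow for almost-holomorphic maps}, arXiv:2009.07242.
\bibitem{St} M.~Struwe, \emph{On the evolution of harmonic mappings of Riemannian surfaces}, Comment. Math. Helv. 60 (1985), 558--581.
\bibitem{To} P.~Topping, \emph{Winding behaviour of finite-time singularities of the harmonic map heat flow}, Math. Z. 247 (2004), 279--302.
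\bibitem{Wa} A.~Waldron, \emph{Long-time existence for Yang--Mills flow}, Invent. Math. 217 (2019), 1069--1147.
\end{thebibliography}

\end{document}
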